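\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\B}{\mathbb{B}^{n}}
\newcommand{\Levi}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Extremal Multipliers and Stein Quotients of Complex Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose $\Gamma$ is a torsion free discrete group of automorphisms of complex hyperbolic space, $\mathbb{CH}^{n}$. We prove the conjecture of Dey and Kapovich that $\mathbb{CH}^{n}/\Gamma$ is a Stein manifold if the critical exponent of $\Gamma$ is less than $2$. More generally, the quotient is holomorphically convex if the critical exponent at infinity is less than $2$. Both bounds are sharp. The proof uses extremal multipliers of the Drury--Arveson space to convert the geometry of an orbit into a plurisubharmonic function.
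\end{abstract}

\tableofcontents

\section{Introduction and Summary}

This section describes the results informally. Precise statements come with the proofs.

Suppose $\Gamma$ is a torsion free discrete group of holomorphic automorphisms of the ball $\B=\mathbb{CH}^{n}$, and set $M=\B/\Gamma$. The critical exponent $\delta(\Gamma)$ is the exponential growth rate of an orbit. It is normalized so that a lattice in $\operatorname{Aut}(\B)$ has exponent $2n$. A group which acts cocompactly on a complex geodesic has exponent $2$, and for such a group $M$ contains a compact curve. Dey and Kapovich \cite{DK} conjectured that \emph{if $\delta(\Gamma)<2$ then $M$ is a Stein manifold}. They proved this for convex cocompact groups. Sarem \cite{Sa} proved it for parabolic groups and for geometrically finite groups, which to our knowledge is the best earlier result.

We prove the conjecture in full. The group need not be finitely generated, and $M$ may have infinitely many cusps and arbitrarily short closed geodesics. In fact most of the proof only involves the geodesic loops which stay outside a large compact subset of $M$. Their growth rate is the exponent at infinity, $\delta_{\infty}(\Gamma)\leq\delta(\Gamma)$. We show that \emph{if $\delta_{\infty}(\Gamma)<2$ then $M$ is holomorphically convex}, whatever the value of $\delta(\Gamma)$. In that case compact analytic subsets are the only obstruction to $M$ being Stein.

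Part of the proof can be phrased using Rochberg's dictionary \cite{Ro} between point sets in $\mathbb{CH}^{n}$ and spaces with complete Pick kernels. Automorphisms of the ball act on the Drury--Arveson kernel by rescaling. Hence expressions in the kernel which are unaffected by rescaling, such as the solutions of extremal problems for multipliers, are geometric invariants. Rochberg uses these invariants to describe finite sets. We apply them to an orbit. The two point extremal multiplier detects when one point lies behind another, and it is also a holomorphic function. Together those facts let us pass from a covering of the orbit by shadows to a plurisubharmonic function.

Section 2 has background, and Section 3 introduces the two exponents. In Section 4 we use the extremal multipliers to attach a plurisubharmonic function $\psi_{X}$ to any countable set $X$ in the ball. Section 5 has the main estimate: if $X$ is an orbit then $\psi_{X}$ tends to infinity on the thick part of $M$. The reason is that, seen from a distant thick point, all but a small portion of the orbit lies in nearly one direction. Otherwise pairs of directions would produce too many long loops. Section 6 deals with the groups that govern the thin part. The main results, Theorems \ref{convex} and \ref{stein}, are assembled in Section 7, and Section 8 lists some questions left open.

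\section{Background and Notation}

For the ball and its geometry see \cite{Ru} and \cite{Go}. For kernels see \cite{AM} and \cite{Ro}, and for discrete groups see \cite{Bo}.

\subsection{The Kernel and Complex Hyperbolic Space}

The Levi form of a smooth real function $f$ is $\Levi f(\xi)=\sum f_{z_{i}\bar{z}_{j}}\xi_{i}\bar{\xi}_{j}$, and we write $\partial f(\xi)=\sum f_{z_{i}}\xi_{i}$. The ball carries the invariant metric
\begin{equation}
\Vert\xi\Vert^{2}=\Levi\bigl(-\log(1-|z|^{2})\bigr)(\xi)=\frac{|\xi|^{2}}{1-|z|^{2}}+\frac{|\langle\xi,z\rangle|^{2}}{(1-|z|^{2})^{2}}. \label{metric}
\end{equation}
Its sectional curvatures lie in $[-4,-1]$. We denote the distance by $\beta$ and the geodesic segment from $x$ to $y$ by $[x,y]$. By the upper curvature bound, each side of a geodesic triangle lies within distance $1$ of the union of the other two. Hence each side of a quadrilateral lies within distance $2$ of the union of the other three. The distance to a convex set is a convex function, and so is the displacement $x\mapsto\beta(x,gx)$ of an isometry $g$.

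The Drury--Arveson kernel is $k_{xy}=k_{x}(y)=(1-\langle y,x\rangle)^{-1}$. For each automorphism $g$ there is a nonvanishing function $\lambda$ with $k_{gx\,gy}=\overline{\lambda(x)}\lambda(y)k_{xy}$ \cite[Thm. 2.2.5]{Ru}. Hence the quantities
\[
\kappa(x,y)=\frac{|k_{xy}|^{2}}{k_{xx}k_{yy}},\qquad m_{xa}(z)=1-\frac{k_{xa}k_{az}}{k_{aa}k_{xz}}
\]
do not change if the same automorphism is applied to all the points involved. The first measures distance. We have $\kappa=\cosh^{-2}\beta$, and so
\begin{equation}
e^{-2\beta(x,y)}\leq\kappa(x,y)\leq4e^{-2\beta(x,y)}. \label{kappa}
\end{equation}
For $x\neq a$ the second is a positive multiple of the multiplier of norm one which vanishes at $a$ and has the largest real part at $x$ \cite[Sec. 3.4]{Ro}. If $a=0$ then
\begin{equation}
\kappa(z,0)=1-|z|^{2},\qquad m_{x0}(z)=\langle z,x\rangle. \label{origin}
\end{equation}
From this and the definitions,
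\begin{equation}
|m_{xa}|<1,\qquad m_{xa}(x)=1-\kappa(x,a),\qquad|1-m_{xa}(z)|^{2}=\frac{\kappa(x,a)\kappa(a,z)}{\kappa(x,z)}. \label{identities}
\end{equation}

\subsection{Plurisubharmonic Functions and the Levi Problem}

All our plurisubharmonic (psh) functions are continuous. A function $f$ is \emph{strictly} psh if near each point, in local coordinates, $f-c|z|^{2}$ is psh for some $c>0$. We use the following standard facts.

The maximum of two strictly psh functions is strictly psh. So is $\chi\circ f$, if $f$ is strictly psh and $\chi$ is smooth and convex with $\chi'>0$. A supremum or a decreasing limit of psh functions is psh if it is finite and continuous. A continuous function $f\geq0$ which is psh on $\{f>0\}$ is psh. Geodesically convex functions on a K\"{a}hler manifold are psh \cite{GW}.

An \emph{exhaustion} is a continuous real function whose sublevel sets $\{f\leq c\}$ are compact. We need the solution of the Levi problem in the following form. For the passage from continuous to smooth functions see also \cite{Ri}.

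\begin{theorem}[Grauert, Narasimhan \cite{Gr}, \cite{Na}]\label{levi}
Suppose a complex manifold $M$ has an exhaustion which is strictly psh outside a compact set. Then $M$ is holomorphically convex, and there is a proper holomorphic map of $M$ onto a Stein space which is biholomorphic outside the preimage of a finite set. If, in addition, $M$ has no compact analytic subset of positive dimension, then $M$ is Stein.
\end{theorem}

\subsection{Discrete Groups\label{groups}}

Throughout, $\Gamma\subset\operatorname{Aut}(\B)$ is discrete and torsion free, and $M=\B/\Gamma$. We identify functions on $M$ with $\Gamma$-invariant functions on the ball. Fix a base point $o$ and set
\[
|g|=\beta(o,go),\qquad d(x)=\beta(x,\Gamma o),\qquad\iota(x)=\inf_{g\in\Gamma,\,g\neq1}\beta(x,gx).
\]
The function $d$ is an exhaustion of $M$. If $\Gamma$ is nontrivial then $\iota$ is positive and continuous.

Each $g\neq1$ in $\Gamma$ is parabolic or loxodromic. It lies in exactly one \emph{maximal elementary subgroup} $P$, the stabilizer in $\Gamma$ of its set of fixed points on the sphere. The group $P$ is its own normalizer in $\Gamma$. Either it is generated by a loxodromic element, or it is \emph{parabolic}, meaning that it fixes one boundary point and preserves the horospheres centered there.

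By the Margulis lemma there is a $\mu>0$ such that, if $\iota(x)\leq\mu$, then all the $g$ with $\beta(x,gx)\leq\mu$ lie in a single maximal elementary subgroup $P(x)$. These facts are in \cite[Sec. 3]{Bo}. We call $x$ \emph{thick} if $\iota(x)\geq\mu$ and \emph{thin} if $\iota(x)\leq\mu$. We have $P(gx)=gP(x)g^{-1}$. By discreteness, $P(x)$ is locally constant on the set of thin points.

\section{Numerical Invariants}

\subsection{The Critical Exponent}

For $E\subset\Gamma$ set
\[
\delta(E)=\inf\Bigl\{\sigma>0:\sum\nolimits_{g\in E}e^{-\sigma|g|}<\infty\Bigr\}.
\]
The \emph{critical exponent} of $\Gamma$ is $\delta(\Gamma)$.

\begin{lemma}\label{series}
If $\delta(\Gamma)<2$ then $u(z)=\sum_{g\in\Gamma}\kappa(z,go)$ is a positive continuous $\Gamma$-invariant function, and $-u$ is strictly psh. In particular $M$ has no compact analytic subset of positive dimension.
\end{lemma}

\begin{proof}
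By (\ref{kappa}) the series converges locally uniformly. By (\ref{origin}) and invariance, each function $-\kappa(\cdot,a)$ is strictly psh. The last statement follows from the maximum principle.
\end{proof}

The absence of compact analytic sets was proved in \cite{DK} using Patterson--Sullivan measures, and there is an extension to larger exponents in \cite{CMW}. The difficulty in the conjecture is to find an exhaustion. For convex cocompact groups the distance to the convex core will do, but in general the core is not compact.

\subsection{The Exponent at Infinity}

For $r>0$ let $\Gamma_{r}$ be the set of $g\in\Gamma$ for which there is a segment $[p,q]$ with
\[
\beta(p,o)\leq r,\qquad\beta(q,go)\leq r,\qquad d\geq r\text{ on }[p,q].
\]
The \emph{exponent at infinity} is
\[
\delta_{\infty}(\Gamma)=\inf_{r>0}\delta(\Gamma_{r}).
\]
Clearly $\delta_{\infty}(\Gamma)\leq\delta(\Gamma)$. This is a version of the entropy at infinity of Schapira and Tapie \cite{ST}. We only use the definition just given.

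Whenever $\delta_{\infty}(\Gamma)<2$ we fix $r>0$ and $0<s<1$ with
\begin{equation}
\delta(\Gamma_{r})<2s. \label{choice}
\end{equation}
We will need some freedom at the ends of the segments. For $L>0$ let $E_{L}$ be the set of $g\in\Gamma$ for which there is a segment $[p,q]$ with
\[
\beta(p,o)\leq L,\qquad\beta(q,go)\leq L,\qquad d\geq r+3\text{ on }[p,q].
\]

\begin{lemma}\label{trim}
If (\ref{choice}) holds then $\delta(E_{L})<2s$ for every $L$. Hence
\[
\sum\nolimits_{g\in E_{L}}(1+|g|)e^{-2s|g|}<\infty.
\]
\end{lemma}

\begin{proof}
Let $g\in E_{L}$ with $|g|>2(L+2)$. This excludes only finitely many $g$. A point of $[o,go]$ which is farther than $L+2$ from both ends is farther than $2$ from $[o,p]$ and from $[q,go]$. It is therefore within $2$ of $[p,q]$, and so $d>r$ at that point. This applies in particular to the midpoint.

Move from the midpoint toward $o$ and toward $go$, stopping at the first points $p'$ and $q'$ where $d=r$. Then $d\geq r$ on $[p',q']$, and $\beta(p',o),\beta(q',go)\leq L+2$. Select $g_{1},g_{2}\in\Gamma$ with $\beta(p',g_{1}o)=\beta(q',gg_{2}o)=r$. They belong to the finite symmetric set $F=\{h\in\Gamma:|h|\leq L+2+r\}$. The segment $g_{1}^{-1}[p',q']$ shows that $g_{1}^{-1}gg_{2}\in\Gamma_{r}$. Thus $g\in F\Gamma_{r}F$, and so $\delta(E_{L})\leq\delta(\Gamma_{r})$.
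\end{proof}

\section{Multipliers, Shadows, and an Extremal Problem\label{extremal}}

No group is involved in this section. We fix numbers $R>0$ and $0<s<1$.

\subsection{Shadows}

Set $t=1-e^{-4R}/8$. The \emph{shadow} of $a$ as seen from $x$ is
\[
S(x,a)=\{z\in\B:\re m_{xa}(z)\leq t\}.
\]
It contains the geometric shadow of a ball, the kind of set used by Sullivan \cite{Su}.

\begin{lemma}\label{shadow}
If $[x,z]$ passes within distance $R$ of $a$ then $z\in S(x,a)$.
\end{lemma}

\begin{proof}
We have $\beta(x,a)+\beta(a,z)\leq\beta(x,z)+2R$. By (\ref{kappa}) and (\ref{identities}) this gives $|1-m_{xa}(z)|^{2}\geq e^{-4R}/4$. Now use the inequality $|1-\lambda|^{2}\leq2(1-\re\lambda)$, which holds for $|\lambda|\leq1$.
\end{proof}

\subsection{Barriers}

Because $s<1$ we can fix $0<\eta<1$ so small that
\[
\varepsilon=s(1-\eta^{2}/2)-s^{2}(1+\eta)^{2}>0.
\]
This is where the value $2$ for the exponent enters. Define the \emph{barrier} $v_{xa}$ to be $1$ on $S(x,a)$, and off that set put
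\[
v_{xa}(z)=\min\left\{1,\left(\frac{\kappa(z,a)}{\eta^{2}(\re m_{xa}(z)-t)^{2}}\right)^{s}\right\}.
\]
This is a positive continuous function on the ball. For every automorphism $g$ we have $v_{gx\,ga}(gz)=v_{xa}(z)$.

\begin{lemma}\label{barrier}
The barriers $v=v_{xa}$ have the following properties.
\begin{enumerate}
\item On the open set $\{v<1\}$ the function $v$ is smooth and $\Levi v(\xi)\leq-\varepsilon v\Vert\xi\Vert^{2}$.
\item The function $\log v$ is $4$-Lipschitz with respect to $\beta$.
\item $v_{xa}(x)\leq C_{0}e^{-2s\beta(x,a)}$, where $C_{0}$ does not depend on $x$ or $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By invariance we may take $a=0$. Set $h(z)=1-|z|^{2}$ and $\ell(z)=\re\langle z,x\rangle-t$. On $\{v<1\}$ we have $h^{1/2}<\eta\ell$ and
\[
v=e^{-s\phi},\qquad\phi=-\log h+2\log\ell.
\]
From (\ref{metric}) we get $|\xi|\leq h^{1/2}\Vert\xi\Vert$ and $|\partial\log h(\xi)|\leq\Vert\xi\Vert$. Hence
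\[
|\partial\log\ell(\xi)|=\frac{|\langle\xi,x\rangle|}{2\ell}\leq\frac{\eta}{2}\Vert\xi\Vert,\qquad|\partial\phi(\xi)|\leq(1+\eta)\Vert\xi\Vert.
\]
Since $\ell$ is pluriharmonic,
\[
\Levi\phi(\xi)=\Vert\xi\Vert^{2}-2|\partial\log\ell(\xi)|^{2}\geq(1-\eta^{2}/2)\Vert\xi\Vert^{2}.
\]
Statement \textbf{(1)} now follows from $\Levi v=v\,(s^{2}|\partial\phi|^{2}-s\Levi\phi)$.

On $\{v<1\}$ the real gradient of $\log v$ has length at most $2s(1+\eta)\leq4$. Since $\log v$ is continuous and vanishes elsewhere, \textbf{(2)} holds.

For \textbf{(3)} we claim that
\[
v_{xa}(x)\leq\left(\frac{4\kappa(x,a)}{\eta^{2}(1-t)^{2}}\right)^{s}.
\]
If $\kappa(x,a)\leq(1-t)/2$ this holds because, by (\ref{identities}), $m_{xa}(x)-t\geq(1-t)/2$. Otherwise the right side exceeds $1$. Now apply (\ref{kappa}).
\end{proof}

\subsection{The Extremal Function of a Set}

Let $X$ be a nonempty countable subset of the ball. A \emph{cover} of $X$ is a finite or countable family $\mathcal{C}=\{(x_{i},a_{i})\}$ of pairs of points of the ball with $X\subset\bigcup S(x_{i},a_{i})$. Covers exist because $a\in S(x,a)$. Set
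\[
V_{\mathcal{C}}=\min\Bigl\{1,\sum\nolimits_{i}v_{x_{i}a_{i}}\Bigr\},\qquad\psi_{X}=\sup_{\mathcal{C}}\,(-\log V_{\mathcal{C}}).
\]
Like the generalized distances of \cite{Ro}, the number $\psi_{X}(x)$ measures how well $x$ can be separated from a set. The definition also borrows from two classical constructions, Hausdorff content and the relative extremal function of pluripotential theory.

\begin{proposition}\label{psi}
The function $\psi_{X}$ is finite, nonnegative, continuous and psh. It is strictly psh on $\{\psi_{X}>0\}$, and it is invariant under every automorphism which preserves $X$. If $X\subset\bigcup_{i}S(x,a_{i})$ then
\begin{equation}
e^{-\psi_{X}(x)}\leq C_{0}\sum\nolimits_{i}e^{-2s\beta(x,a_{i})}. \label{content}
\end{equation}
\end{proposition}

\begin{proof}
Fix a cover $\mathcal{C}$ and let $V_{N}$ be the minimum of $1$ and the sum of the first $N$ barriers. By Lemma \ref{barrier}, $\log V_{N}$ is $4$-Lipschitz. On $\{V_{N}<1\}$ each of those barriers is less than $1$. Hence on that set $V_{N}$ is smooth and
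\[
\Levi(-\log V_{N})(\xi)\geq-\frac{\Levi V_{N}(\xi)}{V_{N}}\geq\varepsilon\Vert\xi\Vert^{2}.
\]
Thus $-\log V_{N}$ is nonnegative and is psh where it is positive, so it is psh on the ball.

These functions decrease to $f_{\mathcal{C}}=-\log V_{\mathcal{C}}$. Therefore $f_{\mathcal{C}}$ is nonnegative, $4$-Lipschitz and psh, and $f_{\mathcal{C}}+\varepsilon\log(1-|z|^{2})$ is psh on $\{f_{\mathcal{C}}>0\}$. Every $f_{\mathcal{C}}$ vanishes on $X$. Hence their supremum $\psi_{X}$ is finite, $4$-Lipschitz and psh.

Suppose $\psi_{X}(z_{0})=\alpha>0$ and let $U$ be the open $\beta$-ball of radius $\alpha/20$ about $z_{0}$. On $U$ we have $\psi_{X}\geq4\alpha/5$. If $f_{\mathcal{C}}(z_{0})\leq\alpha/2$ then $f_{\mathcal{C}}\leq7\alpha/10$ on $U$, so such a cover does not affect the supremum there. All the other $f_{\mathcal{C}}$ are positive on $U$. Hence $\psi_{X}+\varepsilon\log(1-|z|^{2})$ is psh on $U$, and $\psi_{X}$ is strictly psh there.

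An automorphism which preserves $X$ permutes the covers, and that gives the invariance. Finally, (\ref{content}) follows from Lemma \ref{barrier}(3) applied to the cover $\{(x,a_{i})\}$.
\end{proof}

\section{The Geometry of an Orbit}

Suppose $\delta_{\infty}(\Gamma)<2$, with $r$ and $s$ as in (\ref{choice}). We use Section \ref{extremal} with this $s$, with $R=r+4$, and with $X=\Gamma o$. Then $\psi=\psi_{X}$ is a function on $M$.

\begin{theorem}\label{thick}
For every $A>0$ there is a $D$ such that $\psi(x)\geq A$ at every thick point $x$ with $d(x)\geq D$.
\end{theorem}

\begin{proof}
Select $\tau>0$ with $2C_{0}\tau\leq e^{-A}$, and then $T>2$ with $e^{-2s(T-2)}\leq\tau$. Let $x$ be a thick point with $d(x)>T+R$. We construct an economical cover of $X$ by shadows seen from $x$.

\smallskip\noindent\textbf{Visible points.} Call $a\in X$ \emph{visible} if there is a point $p_{a}$ with $\beta(p_{a},a)\leq R$ and $d\geq R$ on $[x,p_{a}]$. Let $Y$ be the set of visible points, and give $a\in Y$ the weight $w(a)=e^{-2s\beta(x,a)}$.

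Given $z\in X$, let $p(z)$ be the first point of $[x,z]$ at which $d=R$. Select $b(z)\in X$ at distance $R$ from $p(z)$. Then $b(z)\in Y$, so $Y$ is not empty. By Lemma \ref{shadow},
\begin{equation}
z\in S(x,b(z)). \label{covered}
\end{equation}

\smallskip\noindent\textbf{Counting pairs.} Say that $a,b\in Y$ are \emph{opposite} if $[a,b]$ passes within distance $T$ of $x$. Write such an ordered pair as $(a,b)=(\gamma o,\gamma go)$ with $\gamma,g\in\Gamma$. We make three observations.

First, $[p_{a},p_{b}]$ lies within distance $1$ of $[x,p_{a}]\cup[x,p_{b}]$. Hence $d\geq R-1=r+3$ on it, and therefore $g\in E_{R}$.

Second, the triangle inequality gives
\[
2(d(x)-T)\leq\beta(a,b)=|g|\leq\beta(x,a)+\beta(x,b).
\]
In particular $w(a)w(b)\leq e^{-2s|g|}$.

Third, $\gamma^{-1}x$ lies within distance $T$ of $[o,go]$. Because $x$ is thick, distinct $\gamma$ give points $\gamma^{-1}x$ which are at least $\mu$ apart. By comparing volumes, a given $g$ therefore arises from at most $C_{1}(1+|g|)$ opposite pairs. Here $C_{1}$ depends only on $n$, $\mu$ and $T$.

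Combining these,
\[
\sum_{(a,b)\text{ opposite}}w(a)w(b)\leq C_{1}\sum_{\substack{g\in E_{R}\\|g|\geq2(d(x)-T)}}(1+|g|)e^{-2s|g|}.
\]
By Lemma \ref{trim} the right side is a tail of a convergent series whose terms do not depend on $x$. Hence there is a $D>T+R$ such that, if $d(x)\geq D$, then
\begin{equation}
\sum_{(a,b)\text{ opposite}}w(a)w(b)\leq\tau^{2}. \label{pairs}
\end{equation}
From now on we assume $d(x)\geq D$.

\smallskip\noindent\textbf{The main direction.} For $a\in Y$ let $Y(a)$ be the set of visible points opposite to $a$. There is an $a_{0}\in Y$ with
\begin{equation}
\sum\nolimits_{b\in Y(a_{0})}w(b)\leq\tau. \label{rest}
\end{equation}
Indeed, suppose this sum exceeded $\tau$ for every choice of $a_{0}$. Then the total weight of $Y$ would also exceed $\tau$, and the left side of (\ref{pairs}) would exceed $\tau^{2}$.

Let $y$ be the point of $[x,a_{0}]$ at distance $T-2$ from $x$. We claim that
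\begin{equation}
X\subset S(x,y)\cup\bigcup\nolimits_{b\in Y(a_{0})}S(x,b). \label{cover}
\end{equation}
Let $z\in X$, $b=b(z)$ and $p=p(z)$. If $b\in Y(a_{0})$ we use (\ref{covered}). Otherwise every point of $[a_{0},b]$ is farther than $T$ from $x$. The same is true of $[b,p]$, because $d(x)-R>T$. Hence $y$ is farther than $2$ from both of these segments. From the quadrilateral with vertices $x,a_{0},b,p$ we see that $y$ is within distance $2$ of $[x,p]\subset[x,z]$. Since $R\geq2$, Lemma \ref{shadow} gives $z\in S(x,y)$. This proves the claim.

By (\ref{content}), (\ref{rest}) and (\ref{cover}),
\[
e^{-\psi(x)}\leq C_{0}\bigl(e^{-2s(T-2)}+\tau\bigr)\leq2C_{0}\tau\leq e^{-A}.\qedhere
\]
\end{proof}

The total weight of $Y$ is never estimated in this proof, and it need not be small. What (\ref{pairs}) shows is that a large weight must be concentrated in one direction, where a single shadow covers it. Series of the type in Lemma \ref{trim}, with each excursion weighted by its length, appear in the work of Pit and Schapira \cite{PS} on finiteness of Gibbs measures.

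\section{Elementary Groups}

The count of pairs breaks down at thin points. There we use functions which come from the elementary subgroups.

\subsection{Parabolic Groups\label{parabolic}}

To describe parabolic groups we replace the ball by the Siegel domain
\[
\{(z,w)\in\mathbb{C}^{n-1}\times\mathbb{C}:h(z,w)=\im w-|z|^{2}>0\}.
\]
The function $\log h$ is a multiple of a Busemann function, so it is Lipschitz. The Heisenberg group $N=\mathbb{C}^{n-1}\times\mathbb{R}$ has the product and the action
\begin{align*}
(\zeta,\theta)(\zeta',\theta')&=(\zeta+\zeta',\ \theta+\theta'+2\im\langle\zeta,\zeta'\rangle),\\
(\zeta,\theta)\cdot(z,w)&=(z+\zeta,\ w+\theta+2i\langle z,\zeta\rangle+i|\zeta|^{2}).
\end{align*}
It acts simply transitively on each level set of $h$. Set $o'=(0,i)$. Then
\begin{equation}
\kappa\bigl(o',(\zeta,\theta)\cdot o'\bigr)=\frac{4}{(2+|\zeta|^{2})^{2}+\theta^{2}}. \label{heisenberg}
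\end{equation}

A discrete parabolic group $P$ is conjugate to a subgroup of $N\rtimes U(n-1)$, where $U(n-1)$ acts on the variable $z$. We use the Bieberbach--Auslander theorem in the form given by Apanasov and Xie \cite{AX}: \emph{$P$ has a nilpotent subgroup of finite index, and, after a further conjugation, there is a connected Lie subgroup $V\subset N$ such that $P$ preserves $V\cdot o'$ and acts cocompactly on it.}

\begin{lemma}\label{cusp}
If $\delta_{\infty}(\Gamma)<2$ then $\delta(P)<2$ for every parabolic subgroup $P$ of $\Gamma$.
\end{lemma}

\begin{proof}
Let $P'$ be a nilpotent subgroup of finite index in $P$ and let $g_{0}\neq1$ be central in $P'$. By compactness in $M$, the function $\iota$ has a positive lower bound $\mu_{0}$ on $\{d\leq r+3\}$. Since $g_{0}$ is parabolic there is a point $y$ with $\beta(y,g_{0}y)<\mu_{0}$.

For $g\in P'$ the displacement of $g_{0}$ is the same at $gy$ as at $y$. By convexity it is less than $\mu_{0}$ on all of $[y,gy]$, and so $d>r+3$ on that segment. Hence $P'\subset E_{L}$ with $L=\beta(o,y)$. By Lemma \ref{trim}, $\delta(P)=\delta(P')<2$.
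\end{proof}

\subsection{Exhaustions for Elementary Quotients}

The next result is known. The cyclic case is in \cite{FI} and the parabolic case is Sarem's \cite{Sa}. We include a proof for completeness.

\begin{proposition}\label{elementary}
Suppose the torsion free discrete group $P$ is generated by a loxodromic element, or is parabolic with $\delta(P)<2$. Then $\B/P$ has a strictly psh exhaustion.
\end{proposition}

\begin{proof}
In the loxodromic case $\delta(P)=0$. Let $u$ be the function of Lemma \ref{series} for the group $P$. The sum of $e^{-u}$ and the distance to the axis is a strictly psh exhaustion.

In the parabolic case let $V$ be as above. It is a real linear subspace of $\mathbb{C}^{n-1}\times\mathbb{R}$. Let $W$ be its projection to $\mathbb{C}^{n-1}$. By considering commutators we see that there are two possibilities:
\begin{enumerate}
\item $V=W\times\mathbb{R}$.
\item $V$ is the graph of a real linear functional on $W$, and $\im\langle\cdot,\cdot\rangle$ vanishes on $W$.
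\end{enumerate}

We first show that $W$ contains no complex line. Suppose it contains $\mathbb{C}e$ with $|e|=1$. Then we are in case \textbf{(1)}, and $V$ contains the discrete group
\begin{equation}
\Lambda=\{(\lambda e,\theta):\lambda\in\mathbb{Z}[i],\ \theta\in\mathbb{Z}\}. \label{lattice}
\end{equation}
By (\ref{heisenberg}) the sum of $\kappa(o',\cdot)$ over $\Lambda\cdot o'$ diverges. That set is uniformly separated and lies within bounded distance of $Po'$. Hence the sum over $Po'$ also diverges, which contradicts $\delta(P)<2$.

Let $Q(z)$ be the square of the Euclidean distance from $z$ to $W$. The group $P$ acts on the variable $z$ by Euclidean isometries which preserve $W$, so $Q$ is $P$-invariant. Its Levi form is $(Q(\xi)+Q(i\xi))/2$, which is positive definite on $\mathbb{C}^{n-1}$ because $W$ contains no complex line. Hence $h+CQ$ is psh for large $C$, and
\[
f_{0}=h+CQ-\log h
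\]
is positive, $P$-invariant and strictly psh. On its sublevel sets both $Q$ and $|\log h|$ are bounded.

In case \textbf{(1)} every point can be written as $\nu(\zeta,0)\cdot(0,ih)$ with $\nu\in V$ and $|\zeta|^{2}=Q$. So each sublevel set lies within bounded distance of $V\cdot o'$, and is therefore compact modulo $P$.

Now consider case \textbf{(2)}. Conjugation by $(\zeta_{0},0)$ sends $(\zeta,\theta)$ to $(\zeta,\theta+4\im\langle\zeta_{0},\zeta\rangle)$. Hence $V=b(W\times\{0\})b^{-1}$ for some $b\in N$. The set
\[
\Sigma=\{\nu b\cdot(0,ih):\nu\in V,\ h>0\}
\]
is the image under $b$ of the part of the domain where $z\in W$ and $\re w=0$. It is thus a totally real, totally geodesic submanifold. The set $V\cdot o'$ lies within bounded distance of $\Sigma$, and therefore so does its closed convex hull $K$.

The function $f_{0}+\beta(\cdot,K)$ is $P$-invariant and strictly psh. A point in one of its sublevel sets is within bounded distance of a point $\nu b\cdot(0,ih')$ of $\Sigma$. Because $\log h$ is Lipschitz, $|\log h'|$ is bounded. So again the sublevel sets lie within bounded distance of $V\cdot o'$.
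\end{proof}

\section{Function Theory on the Quotient}

\subsection{Holomorphic Convexity}

\begin{theorem}\label{convex}
Suppose $\Gamma\subset\operatorname{Aut}(\B)$ is discrete and torsion free, and $\delta_{\infty}(\Gamma)<2$. Then $M=\B/\Gamma$ has a psh exhaustion which is strictly psh outside a compact set. Consequently:
\begin{enumerate}
\item $M$ is holomorphically convex.
\item There is a proper holomorphic map of $M$ onto a Stein space which is biholomorphic outside the preimage of a finite set.
\item $M$ is Stein if and only if it has no compact analytic subset of positive dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\psi$ be the function of Theorem \ref{thick}. By that theorem, for each $c$ the thick points of $M$ with $\psi\leq c$ form a compact set.

Let $P_{1},P_{2},\dots$ represent the conjugacy classes of maximal elementary subgroups of $\Gamma$. By Lemma \ref{cusp} and Proposition \ref{elementary} there are strictly psh $P_{j}$-invariant functions $f_{j}$ on the ball which induce exhaustions of $\B/P_{j}$. After adding constants we may suppose $f_{j}\geq j$.

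If $x$ is thin, write $P(x)=gP_{j}g^{-1}$ and set $f(x)=f_{j}(g^{-1}x)$. This does not depend on the choice of $g$, because $P_{j}$ is its own normalizer. By Section \ref{groups}, $f$ is $\Gamma$-invariant, continuous on the closed set $\{\iota\leq\mu\}$, and strictly psh on the open set $\{\iota<\mu\}$. Its sublevel sets in $M$ are compact. Indeed, $\{f\leq c\}$ is closed and lies in the union of the images of the compact sets $\{f_{j}\leq c\}/P_{j}$ with $j\leq c$.

Let $Z=\{\iota=\mu\}\subset M$. Each set $Z\cap\{\psi\leq c\}$ is compact, so $f$ is bounded on it. Hence there is a smooth convex function $\chi$, with $\chi'>0$, which grows so quickly that $\chi\circ\psi>f$ on $Z$. Define
\[
\Psi=\begin{cases}
\chi\circ\psi & \text{where }\iota\geq\mu,\\
\max\{\chi\circ\psi,f\} & \text{where }\iota\leq\mu.
\end{cases}
\]
Near $Z$ this function equals $\chi\circ\psi$. It is therefore continuous and psh on $M$. It is an exhaustion, because it equals $\chi\circ\psi$ on the thick part and dominates $f$ on the thin part.

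Consider a point where $\Psi>\chi(0)$. If $\psi>0$ there, then $\chi\circ\psi$ is strictly psh nearby by Proposition \ref{psi}, and hence so is $\Psi$. If $\psi=0$ there, then $\iota<\mu$ and $\Psi=f$ nearby. Thus $\Psi$ is strictly psh outside the compact set $\{\Psi\leq\chi(0)\}$. The three statements now follow from Theorem \ref{levi}.
\end{proof}

\subsection{The Conjecture of Dey and Kapovich}

\begin{theorem}\label{stein}
If $\Gamma\subset\operatorname{Aut}(\B)$ is discrete and torsion free, and $\delta(\Gamma)<2$, then $\B/\Gamma$ is a Stein manifold.
\end{theorem}

\begin{proof}
We have $\delta_{\infty}(\Gamma)\leq\delta(\Gamma)<2$. By Lemma \ref{series} the quotient has no compact analytic subset of positive dimension. Apply Theorem \ref{convex}(3).
\end{proof}

For the convex cocompact and geometrically finite groups of \cite{DK} and \cite{Sa}, the thick part of the convex core is compact. Theorem \ref{thick} is the substitute for that compactness.

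\subsection{About the Exponent $2$}

Neither theorem remains true if equality is allowed in its hypothesis. For Theorem \ref{stein} this is shown by the groups which act cocompactly on a complex geodesic. For Theorem \ref{convex} it is shown by a standard cusp; compare \cite{Sa}.

\begin{example}\label{example}
Let $n=2$ and let $\Gamma$ be the group $\Lambda$ of (\ref{lattice}) with $e=1$. By (\ref{heisenberg}), $\delta(\Gamma)=2$, and so $\delta_{\infty}(\Gamma)\leq2$. The horosphere $\{h=1\}$ has compact image in $M$. A point $(z_{0},w_{0})$ with $h>1$ lies on the analytic disk $\{(z,w_{0}):|z|^{2}\leq\im w_{0}-1\}$, whose boundary is in that horosphere. Hence the holomorphic hull of this compact set contains the image of $\{h\geq1\}$, and $M$ is not holomorphically convex.
\end{example}

Theorem \ref{convex} does decide the case $\delta(\Gamma)=2$ when the exponent at infinity is smaller. The identification of the compact analytic sets in the next proof is due to Sarem \cite{Sa}.

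\begin{corollary}
Suppose $\delta_{\infty}(\Gamma)<\delta(\Gamma)=2$. Then $M$ is Stein unless $\Gamma$ preserves a complex geodesic and acts cocompactly on it.
\end{corollary}

\begin{proof}
By Lemma \ref{cusp} the group is not elementary. Set $\Pi_{\zeta}(z)=(1-|z|^{2})|1-\langle z,\zeta\rangle|^{-2}$ for $|\zeta|=1$. The Patterson--Sullivan construction \cite{Su}, \cite{DK} gives a finite measure $\nu$, whose support is the limit set, for which $\Pi=\int\Pi_{\zeta}\,d\nu(\zeta)$ is $\Gamma$-invariant.

At the origin $\Levi\Pi_{\zeta}(\xi)=|\langle\xi,\zeta\rangle|^{2}-|\xi|^{2}$, and automorphisms permute the functions $\Pi_{\zeta}$ up to positive factors. Hence $-\Pi$ is psh. Moreover, if $\Levi\Pi$ vanishes on a nonzero vector $\xi$ at $z$, then the limit set lies in the boundary of the complex geodesic through $z$ tangent to $\xi$.

If $M$ is not Stein then, by Theorem \ref{convex}, it contains an irreducible compact analytic set $Y$ of positive dimension. The function $\Pi$ is constant on $Y$. So each regular point of the preimage $\widetilde{Y}\subset\B$ lies on a complex geodesic whose boundary contains the limit set. The limit set has more than one point, so there is only one such complex geodesic $G$, and it is $\Gamma$-invariant. Thus $\widetilde{Y}\subset G$. Since $\widetilde{Y}$ has positive dimension, $\widetilde{Y}=G$, and $G/\Gamma=Y$ is compact.
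\end{proof}

\section{Beyond Exponent $2$}

We have not settled the case $\delta_{\infty}(\Gamma)=\delta(\Gamma)=2$. There both the construction of the barriers and the count of pairs fail. Are parabolic groups, such as the one in Example \ref{example}, the only groups with those exponents for which $M$ is not Stein? We do not know the answer even if the orbit satisfies the Blaschke condition $\sum_{g}\kappa(o,go)<\infty$.

Also, the count in Theorem \ref{thick} uses only distances. The kernel carries a second kind of geometric data, the angular invariant $\arg k_{xy}k_{yz}k_{zx}$, which vanishes on totally real subspaces \cite{Ro}. Sarem showed that a geometrically finite group which preserves such a subspace has a Stein quotient, whatever its exponent. Perhaps a bound on the angular invariants of the limit set allows the number $2$ in Theorem \ref{stein} to be increased.

\end{document}
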